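# Diagrams of polynomial width and the fundamental theorems of invariant theory for all reductive groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $V$ be a complex vector space of dimension $n$, and let $G\subseteq \mathsf{GL}(V)$ be a reductive group that is the stabilizer of tensors of degree at most $d$. The invariants of $G$ in the mixed tensor powers of $V$ are spanned by diagrams built from these tensors and their conjugates. We show that all linear relations among the diagrams follow from relations that use at most $(2n^2+3)d$ strands at a time, and that every invariant of degree $k$ can be built on $k+(n^2+2)d$ strands. This is a second fundamental theorem with a polynomial bound for every reductive group and every representation. Bounds of this kind were known for particular groups, such as the classical groups and the symmetric group. We also show that the number of strands needed to present the invariants of $G$ is determined, up to a factor polynomial in $n$, by one metric invariant of a maximal compact subgroup. For connected semisimple groups and for primitive subgroups of $\mathsf{SL}(V)$, it is bounded by a polynomial in $n$ alone.

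## 1. Introduction

*All vector spaces are over $\mathbb C$, and reductive groups need not be connected.*

Let $M_n$ be the permutation module of the symmetric group $\mathsf S_n$. Jones [J] proved that the partition algebra $\mathsf P_k(n)$ maps onto $\mathsf{End}_{\mathsf S_n}(M_n^{\otimes k})$. Benkart and Halverson [BH] showed that for every $k\ge n$ the kernel is generated by one essential idempotent in $\mathsf P_n(n)$. Thus no new relation appears beyond $n$ strands, however large $k$ becomes. The same happens at $n+1$ strands for $\mathsf{GL}_n$ [W], and for $\mathsf O_n$ and $\mathsf{Sp}_{2n}$ [HX, LZ, RW]. Each of these results uses the combinatorics of one particular diagram algebra. It is natural to ask whether the phenomenon belongs to these few groups or to invariant theory in general.

Every reductive group $G\subseteq\mathsf{GL}(V)$ has a diagram calculus. For a suitable Hermitian form on $V$, the group is the stabilizer of a finite list $t$ of mixed tensors that is closed under conjugation. We call such a list a *system*. Brauer diagrams with coupons labeled by the tensors of $t$ form a category $\mathcal D$, and evaluating them gives a functor $\Phi_t$ to the representations of $G$. Schrijver [Sc] showed that $\Phi_t$ is full, which is a first fundamental theorem. As in [LZ, RW], a second fundamental theorem concerns the generators of $\ker\Phi_t$ as a tensor ideal.

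A diagram has *width* at most $w$ if it can be drawn in layers with at most $w$ strands between consecutive layers. A relation of width at most $w$ is therefore an identity in a single finite-dimensional centralizer algebra, namely that of the sum of the mixed tensor powers of degree at most $w$.

In this paper, we

1. prove a division theorem with polynomial bounds on the orbit of $t$ (*Theorem 3.4*);
2. bound the width needed to build an invariant (*Theorem 4.2*);
3. bound the width of a generating set of relations (*Theorem 4.3*), and show that the bound is optimal up to a factor $O(n)$ when $d\ge n$ (*Example 4.5*);
4. show that closed diagrams of polynomial width classify systems up to unitary equivalence (*Corollary 4.7*);
5. determine the least possible width of a presentation up to a factor polynomial in $n$ (*Theorem 5.4*).

The following theorem combines Theorems 4.2 and 4.3.

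**Theorem 1.1** (Fundamental theorems for reductive groups). *Let $\dim V=n$, let $t$ be a system of tensors of degree at most $d$, and let $G$ be its stabilizer.*

*(a) Every $G$-invariant tensor of degree $k$ is a linear combination of values of diagrams of width at most $k+(n^2+2)d$.*

*(b) The tensor ideal $\ker\Phi_t$ is generated by finitely many relations of width at most $(2n^2+3)d$.*

The bounds depend neither on $G$ nor on the number of tensors in $t$.

Let $\mathsf D(G)$ be the least $w$ for which the invariants of $G$ have a presentation with generators of degree at most $w$ and relations of width at most $w$. In Section 5 we attach to $G$ a number $\kappa(G)\ge1$. It measures how close to the identity one must be before the logarithm of a unitary element of $G$ lies in the Lie algebra of $G$.

**Theorem 1.2.** *Every reductive group $G\subseteq\mathsf{GL}_n$ satisfies*
$$\kappa(G)\le\mathsf D(G)\le 4000\,n^{9/2}\,\kappa(G).$$
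*If $G$ is connected and semisimple, or is a primitive subgroup of $\mathsf{SL}_n$, then $\kappa(G)\le\max(13,n)$. If $G$ is finite, then $\kappa(G)$ is at most the largest order of an element of $G$.*

The translation between diagrams and polynomial functions in Section 2.3 is known; see Derksen and Makam [DM2] and Meir [Me]. Together with Hilbert's basis theorem, it shows that $\ker\Phi_t$ is finitely generated, but it gives no bound. Degree bounds in invariant theory, such as those of [De], count coupons, and in general they must be exponential in $n$ [DM1] (compare Example 4.6). Kodiyalam and Tupurani [KT] gave finite presentations of finite-depth subfactor planar algebras in terms of the depth. Among reductive groups, that approach applies only to the finite ones. For tori, bounds on width are closely related to the Steinitz rearrangement lemma [GS]. We know of no earlier polynomial bound for general $G$.

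Our main tool is Skoda's $L^2$ division theorem [Sk]. Its use for effective Nullstellensätze goes back to Brownawell [Bw]; see also Ein and Lazarsfeld [EL]. Here we apply it on the group $\mathsf{GL}(V)$, and we measure functions by their highest weights in place of their degrees.

## 2. Diagrams and Their Evaluation

### 2.1 Tensor notation

Let $V=\mathbb C^n$ with orthonormal basis $e_1,\dots,e_n$. Put $H=\mathsf{GL}(V)$ and $U=\mathsf U(V)$. A *word* $X$ is a tensor product of copies of $V$ and $V^*$, and $|X|$ is the number of factors. The empty word is $\mathbf 1$. An element of $X$ is a tensor of *degree* $|X|$.

The antilinear map exchanging $e_i$ and $e_i^*$ sends a tensor $v\in X$ to its *conjugate* $\bar v\in\bar X$. It satisfies $\overline{hv}=(h^*)^{-1}\bar v$ for $h\in H$.

Fix an integer $d\ge1$. A *system of degree at most $d$* is a list $t=(t_1,\dots,t_r)$ with $t_i\in X_i$ and $|X_i|\le d$, together with an involution $i\mapsto\bar\imath$ such that $t_{\bar\imath}=\bar t_i$. We view $t$ as a point of
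$$W=X_1\oplus\cdots\oplus X_r .$$

The stabilizer $G$ of $t$ is *self-adjoint*, meaning that it is closed under $h\mapsto h^*$. A self-adjoint algebraic group $G$ is reductive, and $K=G\cap U$ is Zariski dense in it. Every reductive subgroup of $H$ is conjugate to a self-adjoint one [Mo]. Every self-adjoint group is the stabilizer of a system, and Theorem 5.4 proves this with a bound on $d$.

For a Hermitian operator $A$ we have $\langle A\bar v,\bar v\rangle=-\langle Av,v\rangle$. Hence $t$ is a critical point of the norm on its orbit $O=Ht$. By the Kempf–Ness theorem [KN],

$$O\text{ is closed in }W,\text{ and the critical points of the norm on }O\text{ form the orbit }Ut.\tag{2.1}$$

For a highest weight $\lambda=(\lambda_1\ge\dots\ge\lambda_n)$ of $H$, let $V_\lambda$ be the irreducible module, and put $|\lambda|=\sum_i|\lambda_i|$. Then $V_\lambda$ occurs in some word of length at most $k$ if and only if $|\lambda|\le k$. This condition is unchanged by duality.

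For a rational $H$-module $M$, let $M_{\le k}$ be the sum of its submodules isomorphic to some $V_\lambda$ with $|\lambda|\le k$. If $M$ is an $H$-algebra, then $M_{\le k}M_{\le l}\subseteq M_{\le k+l}$. By complete reducibility, a surjection $M\to M'$ maps $M_{\le k}$ onto $M'_{\le k}$.

### 2.2 The diagram category

Let $\mathcal D$ be the free $\mathbb C$-linear symmetric monoidal category on a dual pair of objects $V,V^*$ and morphisms $c_i:\mathbf 1\to X_i$ for $1\le i\le r$, with a closed loop equal to $n$. Its objects are the words. Its morphisms are linear combinations of oriented Brauer diagrams with *coupons* $c_i$.

A *layer* is a morphism $\mathrm{id}\otimes b\otimes\mathrm{id}$, where $b$ is a crossing, a cup, a cap or a coupon. A diagram has *width at most $w$* if it is a composite of layers in which every word that occurs has length at most $w$. Let $\mathcal D_w(X,Y)$ be the span of these diagrams from $X$ to $Y$.

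A diagram $X\to Y$ without coupons has width at most $\max(|X|,|Y|)$, because all its caps can be applied before any of its cups.

Each point $y\in W$ defines a functor $\Phi_y$ from $\mathcal D$ to vector spaces, which sends $c_i$ to $y_i$. A *relation* is an element of $\ker\Phi_t$. It has width at most $w$ if it lies in some $\mathcal D_w(X,Y)$.

**Example 2.2.** The tensors $\sum_i e_i^{\otimes2}$ and $\sum_i e_i^{\otimes3}$ and their conjugates have stabilizer $\mathsf S_n$. Under $\Phi_t$, the diagrams act as multiples of partition diagrams. This is the case treated in [J, BH].

### 2.3 Diagrams as covariants

Let $R=\mathbb C[W]$. A morphism $a:X\to Y$ of $\mathcal D$ gives an equivariant polynomial map $y\mapsto\Phi_y(a)$, that is, an element
$$\Theta(a)\in\big(R\otimes\mathrm{Hom}(X,Y)\big)^H .$$
We call its matrix entries, which lie in $R$, the *entries* of $a$.

Let $I\subseteq R$ be the ideal of $O$, and put $\mathcal A=R/I=\mathbb C[O]$. By equivariance, $a$ is a relation exactly when its entries lie in $I$.

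**Proposition 2.3.**

*(a) Every element of $(R\otimes\mathrm{Hom}(X,Y))^H$ has the form $\Theta(a)$. The kernel of $\Theta$ is the tensor ideal generated by the antisymmetrizer on $V^{\otimes(n+1)}$.*

*(b) If the entries of relations $a_\alpha:\mathbf 1\to Z_\alpha$ generate the ideal $I$, then the $a_\alpha$ and this antisymmetrizer generate $\ker\Phi_t$.*

*Proof.* (a) Fix $m_1,\dots,m_r\ge 0$, and put $Z=\bigotimes_iX_i^{\otimes m_i}$ and $\Sigma=\prod_i\mathsf S_{m_i}$. The diagrams $X\to Y$ with $m_i$ coupons $c_i$ correspond to the $\Sigma$-orbits of coupon-free diagrams $Z\otimes X\to Y$.

By the fundamental theorems for $\mathsf{GL}_n$ [W], the span of the coupon-free diagrams, modulo the ideal of the antisymmetrizer, is $\mathrm{Hom}_H(Z\otimes X,Y)$. The space of $\Sigma$-coinvariants of the latter is the space of equivariant polynomial maps $W\to\mathrm{Hom}(X,Y)$ of multidegree $(m_i)$.

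(b) The entries of the $a_\alpha$ give an equivariant surjection $R\otimes\bigoplus_\alpha Z_\alpha^*\to I$. Tensor it with $\mathrm{Hom}(X,Y)$ and take invariants. By (a), every element of $(I\otimes\mathrm{Hom}(X,Y))^H$ then has the form $\Theta\big(\sum_\alpha b_\alpha\circ(a_\alpha\otimes\mathrm{id}_X)\big)$. The claim follows from the description of $\ker\Theta$. ∎

### 2.4 Diagrams of bounded width

Fix $w$. Let $F\subseteq R$ be the span of the entries of all elements of $\mathcal D_w(\mathbf 1,X)$, as $X$ ranges over the words of length at most $w$. It is an $H$-submodule of $R_{\le w}$, and it contains $1$.

**Lemma 2.4.**

*(a) If $|X|\le w$, then $(F\otimes X)^H=\Theta\big(\mathcal D_w(\mathbf 1,X)\big)$.*

*(b) For every linear function $x\in W^*$ we have $x\,F_{\le w-d}\subseteq F$.*

*Proof.* (a) The inclusion $\supseteq$ is clear. The module $F$ is a quotient of $\bigoplus_aY_a^*$, where $a:\mathbf 1\to Y_a$ runs over the diagrams of width at most $w$. An $H$-map $X^*\to F$ lifts to this direct sum. So every element of $(F\otimes X)^H$ is a finite sum $\sum_ab_a\circ\Theta(a)$ with $b_a\in\mathrm{Hom}_H(Y_a,X)$. Each $b_a$ is a combination of coupon-free diagrams, and these have width at most $w$.

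(b) By (a), an irreducible submodule of $F_{\le w-d}$ is spanned by the entries of some $a\in\mathcal D_w(\mathbf 1,X)$ with $|X|\le w-d$. Then $(\mathrm{id}_X\otimes c_i)\circ a$ has width at most $w$. Its entries are the products of the entries of $a$ with the coordinates on $X_i$. ∎

## 3. Division on a Closed Orbit

### 3.1 Growth and highest weights

Every $h\in H$ can be written $h=u\,e^{\xi}u'$, where $u,u'\in U$ and $\xi=\mathrm{diag}(\xi_1\ge\dots\ge\xi_n)$ is real. Define
$$s(h)=\max(\|h\|,\|h^{-1}\|)=e^{\max_i|\xi_i|},\qquad \vartheta(h)=\prod_{i<j}e^{\xi_i-\xi_j},$$
where $\|\cdot\|$ is the operator norm. The function $\vartheta(h)$ is the operator norm of $h$ on the irreducible module of highest weight $(n-1,n-3,\dots,1-n)$. Hence $\log s$ and $\log\vartheta$ are plurisubharmonic.

Let $dh$ be Lebesgue measure on $H\subset\mathbb C^{n^2}$. The Haar measure $|\det h|^{-2n}dh$ is a constant multiple of $\prod_{i<j}\sinh^2(\xi_i-\xi_j)\,d\xi\,du\,du'$. We remove its exponential growth by setting

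$$d\nu=\vartheta^{-2}|\det h|^{-2n}\,dh=\mathrm{const}\cdot\prod_{i<j}\big(1-e^{-2(\xi_i-\xi_j)}\big)^2\,d\xi\,du\,du'.\tag{3.1}$$

In particular, $\int s^{-2\varepsilon}d\nu<\infty$ for every $\varepsilon>0$.

We filter $\mathbb C[H]$ using left translation. Thus $\mathbb C[H]_{\le k}$ is spanned by the matrix coefficients of the words of length at most $k$, and each of its elements is $O(s^k)$. The next lemma is a converse.

**Lemma 3.2.** *Let $c\ge0$. If $f$ is holomorphic on $H$ and $\int|f|^2s^{-2c}d\nu<\infty$, then $f\in\mathbb C[H]_{\le c}$.*

*Proof.* Let $\pi_\lambda$ be the representation on $V_\lambda$ and $\chi_\lambda$ its character. Put
$$f_\lambda(h)=\dim V_\lambda\int_U\overline{\chi_\lambda(u)}\,f(uh)\,du .$$
On $U$ this is a Peter–Weyl component of $f$. Since it is holomorphic, $f_\lambda(h)=\mathrm{tr}(M\pi_\lambda(h))$ on all of $H$, for some matrix $M$. The measure $s^{-2c}d\nu$ is $U$-invariant, so $f_\lambda$ is square integrable for it.

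Suppose that $M\ne0$ and $|\lambda|>c$. By Schur orthogonality, the mean of $|f_\lambda(ue^\xi u')|^2$ over $u$ and $u'$ is a positive multiple of $\mathrm{tr}\,\pi_\lambda(e^{2\xi})$. This trace is at least $e^{2\langle\lambda,\xi\rangle}$.

Put $\xi^0=(\operatorname{sgn}\lambda_1,\dots,\operatorname{sgn}\lambda_n)$. Consider the points $\xi=\tau\xi^0+\zeta$, where $\tau\ge0$ and $\zeta$ lies in a small closed ball inside the open Weyl chamber. On this set the density in (3.1) is bounded below, and
$$\langle\lambda,\xi\rangle-c\max_i|\xi_i|\ge\tau(|\lambda|-c)-O(1).$$
The set has infinite volume, which contradicts square integrability.

Therefore $f$ equals $\sum_{|\lambda|\le c}f_\lambda$ on $U$, and hence on $H$. ∎

### 3.2 The division theorem

We use Skoda's theorem in the following form.

**Theorem 3.3** [Sk, Théorème 1]. *Let $\Omega\subseteq\mathbb C^q$ be a pseudoconvex domain, let $\varphi$ be plurisubharmonic on $\Omega$, and let $\varepsilon>0$. Let $g=(g_1,\dots,g_p)$ be holomorphic and not identically zero, with $p>q$. If $f$ is holomorphic and*
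$$\int_\Omega|f|^2|g|^{-2(q+1+\varepsilon)}e^{-\varphi}<\infty,$$
*then $f=\sum_jg_jf_j$ with holomorphic functions $f_j$ satisfying*
$$\int_\Omega|f_j|^2|g|^{-2(q+\varepsilon)}e^{-\varphi}<\infty .$$
*Both integrals are taken with respect to Lebesgue measure.*

Choose linear functions $x_1,\dots,x_p$ spanning $W^*$, with repetitions if necessary so that $p>n^2$. Let $\mathfrak m\subset\mathcal A$ be the maximal ideal of the point $t$.

**Theorem 3.4.**

*(a) If $y\in W\setminus O$, then $1=\sum_j\big(x_j-x_j(y)\big)f_j$ in $\mathcal A$, for some $f_j\in\mathcal A_{\le n^2d}$.*

*(b) Let $e\in\{1,2\}$ and $f\in\mathfrak m^e\cap\mathcal A_{\le k}$. Then $f=\sum_j\big(x_j-x_j(t)\big)f_j$ for some $f_j\in\mathfrak m^{e-1}\cap\mathcal A_{\le k+n^2d}$.*

*Proof.* Put $q=n^2$, and fix $0<\varepsilon<1/(d+1)$. In case (b), set $y=t$. The orbit map identifies $\mathcal A$ with the algebra of right $G$-invariant functions in $\mathbb C[H]$. Let
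$$g_j(h)=x_j(ht)-x_j(y),$$
so that $|g|=O(s^d)$. If $g$ vanishes identically, then $O=\{y\}$ and there is nothing to prove.

*Claim.* Let $f\in\mathcal A$ satisfy $|f|\le Cs^k|g|^{q+1+\varepsilon}$ on $H$, for an integer $k\ge0$. Then $f=\sum_jg_jf_j$ with $f_j\in\mathcal A_{\le k+qd}$. If $y=t$, we can take $f_j\in\mathfrak m$.

The domain $H$ is pseudoconvex. Apply Theorem 3.3 with
$$\varphi=2(k+\varepsilon)\log s+2\log\vartheta+2n\log|\det| .$$
The integral in the hypothesis is at most $C^2\int s^{-2\varepsilon}d\nu$, which is finite. We obtain $f=\sum_jg_jf_j$, where the $f_j$ are holomorphic and

$$\int|f_j|^2\,|g|^{-2(q+\varepsilon)}\,s^{-2(k+\varepsilon)}\,d\nu<\infty.\tag{3.5}$$

Since $|g|=O(s^d)$, Lemma 3.2 applies with $c=k+qd+(d+1)\varepsilon$. As $c<k+qd+1$, it gives $f_j\in\mathbb C[H]_{\le k+qd}$.

If $y=t$, then $g$ vanishes on $G$. So $|g|^{-2(q+\varepsilon)}$ is not integrable near any point of $G$, and (3.5) forces $f_j$ to vanish on $G$.

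Finally, average each $f_j$ over right translations by $K$. This preserves the identity $f=\sum_j g_jf_j$, the filtration, and the vanishing on $G$. The averaged functions lie in $\mathcal A$, which proves the claim.

(a) By (2.1), the orbit $O$ is closed, so $|g|$ is bounded below by a positive constant. Apply the claim to $f=1$ with $k=0$.

(b) The $g_j$ generate $\mathfrak m$. Hence there is a polynomial $P$, all of whose terms have degree between $e$ and $q+1$, such that
$$f'=f-P(g)\in\mathfrak m^{q+2}.$$
The subset of $O$ where $|g|\le1$ is compact, by (2.1), and on it $|f'|=O(|g|^{q+2})$. Where $|g|\ge1$, we have $|f'|=O(s^k+|g|^{q+1})$. So the claim applies to $f'$.

It remains to write $P(g)=\sum_jg_jP_j(g)$, where the terms of $P_j$ have degree between $e-1$ and $q$. Then $P_j(g)\in\mathfrak m^{e-1}\cap\mathcal A_{\le qd}$, as required. ∎

## 4. The Image and the Kernel of $\Phi_t$

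### 4.1 Invariants come from narrow diagrams

Fix $w$, let $F$ be as in Section 2.4, and let $N$ be the image of $F$ in $\mathcal A$. By Frobenius reciprocity, $\mathcal A_{\le w}$ is finite dimensional, and hence so is $N$.

Give $\mathcal A$ the $U$-invariant inner product
$$\langle f,f'\rangle=\int_Uf(ut)\,\overline{f'(ut)}\,du .$$
It is positive definite because $Ut$ is Zariski dense in $O$. Let $\mathsf p:\mathcal A\to N$ be the orthogonal projection. It commutes with $U$, so it preserves each $\mathcal A_{\le k}$.

**Lemma 4.1.** *If $x\in W^*$ and $f\in\mathcal A_{\le w-2d}$, then $\mathsf p(xf)=x\,\mathsf p(f)$.*

*Proof.* Lemma 2.4(b) gives $W^*\cdot N_{\le w-d}\subseteq N$. In particular $x\,\mathsf p(f)\in N$. So it suffices to show that $xf'\perp N$, where $f'=f-\mathsf p(f)$.

Since $xf'\in\mathcal A_{\le w-d}$ and distinct isotypic components are orthogonal, we need only pair $xf'$ with elements $z\in N_{\le w-d}$. The list $t$ is closed under conjugation, so there is a linear function $x^\dagger\in W^*$ that agrees with $\bar x$ on $Ut$. Then $x^\dagger z\in N$, and
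$$\langle xf',z\rangle=\langle f',x^\dagger z\rangle=0. \qquad∎$$

**Theorem 4.2** (First Fundamental Theorem). *If $w\ge k+(n^2+2)d$, then $\mathcal A_{\le k}\subseteq N$. Consequently $X^G=\Phi_t\big(\mathcal D_w(\mathbf 1,X)\big)$ for every word $X$ of length at most $k$.*

*Proof.* Let $f\in\mathcal A_{\le k}$. By Theorem 3.4(b),
$$f-f(t)=\sum_j\big(x_j-x_j(t)\big)f_j\qquad\text{with }f_j\in\mathcal A_{\le w-2d}.$$
Apply $\mathsf p$, using Lemma 4.1 and $\mathsf p(1)=1$, and evaluate at $t$. This gives $(\mathsf pf)(t)=f(t)$. The same holds for every $U$-translate of $f$. Hence $\mathsf pf=f$ on $Ut$, and so $f\in N$.

Now let $|X|\le k$. Evaluation at $t$ identifies $(\mathcal A\otimes X)^H$ with $X^G$. By the first part, $(\mathcal A\otimes X)^H=(N\otimes X)^H$, and this is the image of $(F\otimes X)^H$. Lemma 2.4(a) completes the proof. ∎

### 4.2 The kernel is generated by narrow relations

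**Theorem 4.3** (Second Fundamental Theorem). *Let $w=(2n^2+3)d$. The ideal $I$ is generated by the entries of finitely many relations $\mathbf 1\to X$ of width at most $w$. These relations, together with the antisymmetrizer on $n+1\le w$ strands, generate the tensor ideal $\ker\Phi_t$.*

*Proof.* Let $J\subseteq I$ be the ideal of $R$ generated by $F\cap I$. It is $H$-stable. By Lemma 2.4(a), each irreducible submodule of $F\cap I$ is spanned by the entries of a relation $\mathbf 1\to X$ of width at most $w$. By Hilbert's basis theorem, finitely many such submodules generate $J$. In view of Proposition 2.3(b), it remains to prove that $J=I$.

Put $k=(n^2+1)d$. By Theorem 4.2, each $f_j\in\mathcal A_{\le k}$ lifts to some $\tilde f_j\in F_{\le k}$. Suppose that $\ell$ is an affine linear function on $W$, that $y\in W$, and that $\ell=\sum_j(x_j-x_j(y))f_j$ in $\mathcal A$ with $f_j\in\mathcal A_{\le k}$. Since $k\le w-d$, Lemma 2.4(b) gives

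$$\ell-\sum_j\big(x_j-x_j(y)\big)\tilde f_j\ \in\ F\cap I\subseteq J.\tag{4.4}$$

First let $y\notin O$. Theorem 3.4(a) and (4.4), with $\ell=1$, give an element of $J$ whose value at $y$ is $1$. So the zero set of $J$ is exactly $O$.

Next let $\eta\in W^*$ vanish on the tangent space $T_tO$, and put $\ell=\eta-\eta(t)$. The restriction of $\ell$ to $O$ lies in $\mathfrak m^2\cap\mathcal A_{\le d}$. Theorem 3.4(b) supplies coefficients $f_j\in\mathfrak m\cap\mathcal A_{\le k}$. Since $\tilde f_j(t)=0$, the element (4.4) with $y=t$ has differential $\eta$ at $t$. Thus the Zariski tangent space of $\operatorname{Spec}R/J$ at $t$ is $T_tO$.

The local ring of $R/J$ at $t$ therefore has embedding dimension equal to its dimension. It is regular, and hence reduced. By $H$-invariance, the same holds at every point of $O$. So $J$ is radical, and $J=I$. ∎

### 4.3 Examples and a consequence

**Example 4.5.** The factor $d$ and one factor $n$ in Theorem 4.3 are both necessary. Let $d\ge n\ge2$, and let $t$ consist of the tensors
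$$e_i\otimes e_i^*,\qquad e_i^{\otimes d}\qquad(1\le i\le n),\qquad t_0=e_1\otimes\cdots\otimes e_n,$$
and their conjugates. We claim that the relations of width at most $w$ do not generate $\ker\Phi_t$ if $2w<n\lfloor d/2\rfloor$.

Choose $\omega\in\mathbb C^\times$ with $\omega^d\ne1$. Obtain $y$ from $t$ by multiplying $t_0$ by $\omega$ and $\bar t_0$ by $\omega^{-1}$. A matrix that fixes the other tensors is diagonal, and its entries are $d$th roots of unity. Hence $y\notin O$.

For a diagram $a$, let $z(a)$ be the number of coupons $t_0$ minus the number of coupons $\bar t_0$. Then $\Phi_y(a)=\omega^{z(a)}\Phi_t(a)$. Moreover, $\Phi_t(a)$ is a weight vector for the diagonal torus, and every coordinate of its weight is congruent to $z(a)$ modulo $d$.

Suppose that $a$ has width at most $w$ and that $\Phi_t(a)\ne0$. Each initial composite of the layers of $a$ has a nonzero value, so its weight has $\ell^1$-norm at most $2w$. The running value of $z$ therefore never reaches $\pm\lfloor d/2\rfloor$. Hence $|z(a)|<\lfloor d/2\rfloor$, and the weight of $\Phi_t(a)$ determines $z(a)$.

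It follows that a relation of width at most $w$ is a sum of relations on each of which $z$ is constant. So it is killed by $\Phi_y$. If such relations generated $\ker\Phi_t$, then $I$ would vanish at $y$, contrary to $y\notin O$.

**Example 4.6.** Width cannot be replaced by the number of coupons in Theorem 4.2. Take the tensors $e_1$, $e_i\otimes e_i^*$ for $i\le n$, and $e_i\otimes e_i\otimes e_{i+1}^*$ for $i<n$, together with their conjugates. Here $d=3$ and $G$ is trivial.

Grade tensors by giving $e_i$ the weight $2^{i-1}$ and $e_i^*$ the weight $-2^{i-1}$. All coupons other than $e_1$ and $e_1^*$ then have weight $0$. So any expression for the invariant $e_n$ involves a diagram with at least $2^{n-1}$ coupons.

It is known that the values of all closed diagrams determine a system up to unitary equivalence; see [Y] for the real orthogonal version. Theorem 4.3 shows that narrow diagrams suffice.

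**Corollary 4.7.** *Let $t,y\in W$ be systems of degree at most $d$ with the same involution. If $\Phi_t(a)=\Phi_y(a)$ for every diagram $a:\mathbf 1\to\mathbf 1$ of width at most $(2n^2+4)d$, then $y\in Ut$.*

*Proof.* Let $w=(2n^2+3)d$, and let $a\in\mathcal D_w(\mathbf 1,X)$ be a relation for $t$. Form $a^*$ by reversing the layers of each diagram in $a$ and conjugating the coefficients. The reverse of a coupon $c_i$ is the coupon $c_{\bar\imath}$ followed by crossings and caps, so $a^*a$ has width at most $w+d$. Then
$$|\Phi_y(a)|^2=\Phi_y(a^*a)=\Phi_t(a^*a)=|\Phi_t(a)|^2=0 .$$
By Theorem 4.3, $I$ vanishes at $y$, so $y\in O$. Being a system, $y$ is a critical point of the norm. Hence $y\in Ut$ by (2.1). ∎

## 5. Connections with the Geometry of the Compact Form

### 5.1 The invariant $\kappa(G)$

Let $G\subseteq H$ be self-adjoint. Put $K=G\cap U$, and let $\mathfrak k$ be its Lie algebra.

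**Definition 5.1.** Let $\gamma$ be the largest number in $(0,2\pi]$ such that every skew-Hermitian $A$ with $\|A\|<\gamma$ and $e^A\in K$ lies in $\mathfrak k$. Put
$$\kappa(G)=2\pi/\gamma .$$
Let $\mathsf d(G)$ be the least $d\ge1$ such that $G$ is the stabilizer of its invariant tensors of degree at most $d$. Let $\mathsf D(G)$ be the least $w\ge1$ such that $G$ is the stabilizer of a system $t$ of degree at most $w$ for which $\ker\Phi_t$ is generated by relations of width at most $w$.

The number $\gamma$ exists because $K$ is a closed Lie subgroup of $U$. For an arbitrary reductive group, we apply the definitions to a self-adjoint conjugate. For example, the group of $m$th roots of unity in $\mathsf{GL}_1$ has $\kappa=\mathsf d=m$.

Write $|\cdot|$ for the Hilbert–Schmidt norm and $\mathrm{dist}$ for the corresponding bi-invariant Riemannian distance on $U$. Then
$$|u-v|\le\mathrm{dist}(u,v)\le\tfrac\pi2\,|u-v| .$$
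Put $\ell(u)=\mathrm{dist}(u,K)$. By bi-invariance, $\ell(uv)\le\ell(u)+\ell(v)$ and $\ell(u^{-1})=\ell(u)$.

**Lemma 5.2.** *If $K'\supseteq K$ is a subgroup of $U$ on which $\ell<\gamma/120$, then $K'=K$.*

*Proof.* Put $r=\gamma/30$. We first show that $\ell(e^B)\ge|B|/2$ for every skew-Hermitian $B\perp\mathfrak k$ with $|B|\le r$.

If not, there is an element $k\in K$ with $\mathrm{dist}(e^B,k)<|B|/2$. Then $k=e^Z$ with $|Z|\le3r/2<\gamma$, so $Z\in\mathfrak k$. Both $B$ and $Z$ have norm at most $\pi/10$. The exponential series gives
$$|e^B-e^Z-(B-Z)|\le(e^{\pi/10}-1)\,|B-Z|\le\tfrac12|B-Z| .$$
Hence $|e^B-e^Z|\ge\frac12|B-Z|\ge\frac12|B|$, a contradiction.

Now suppose that $u\in K'\setminus K$. A shortest geodesic from $K$ to $u$ leaves $K$ orthogonally. After multiplying $u$ by an element of $K$, we may therefore assume that $u=e^A$, where $A\perp\mathfrak k$ and $0<|A|<r/4$. Some integer multiple $B$ of $A$ satisfies $r/2\le|B|\le r$. Then $e^B\in K'$ and $\ell(e^B)\ge r/4$, contrary to the hypothesis. ∎

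### 5.2 Comparing $\kappa(G)$, $\mathsf d(G)$ and $\mathsf D(G)$

We need a probability density on $U$ of low degree that is concentrated near the identity. The sine weights below are adapted from the estimation of unitary gates; see Yang, Renner and Chiribella [YRC].

**Lemma 5.3.** *For each integer $L\ge2$, there is a probability density $\phi$ on $U$ that is a combination of matrix coefficients of words of length at most $Ln(n+1)$ and satisfies*
$$\int_U\mathrm{dist}(v,1)\,\phi(v)\,dv\le\frac{\pi^2\sqrt n}{2L}.$$

*Proof.* For $j\in\{1,\dots,L-1\}^n$, define
$$\lambda(j)_i=(n-i)L+j_i,\qquad a_j=\prod_{i=1}^n\sqrt{2/L}\,\sin(\pi j_i/L).$$
The weights $\lambda(j)$ are distinct, each is strictly decreasing, and $|\lambda(j)|\le Ln(n+1)/2$. Also $\sum_ja_j^2=1$. So
$$\phi=\Big|\sum_ja_j\chi_{\lambda(j)}\Big|^2$$
is a probability density of the stated form.

By Pieri's rule, $\mathrm{tr}(v)\,\chi_{\lambda(j)}(v)$ is the sum of the $n$ characters obtained by raising one entry of $\lambda(j)$ by $1$. We also have
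$$\sum_{m=1}^{L-1}\sin\frac{\pi m}L\,\sin\frac{\pi(m+1)}L=\frac L2\cos\frac\pi L .$$
Orthogonality of characters now gives $\int\mathrm{tr}(v)\,\phi(v)\,dv=n\cos(\pi/L)$. Therefore
$$\int|v-1|^2\phi(v)\,dv=2n\big(1-\cos(\pi/L)\big)\le n\pi^2/L^2 .$$
The lemma follows from the Cauchy–Schwarz inequality. ∎

**Theorem 5.4.** *For every self-adjoint $G\subseteq\mathsf{GL}_n$,*
$$\kappa(G)\le\mathsf d(G)\le756\,n^{5/2}\kappa(G)\qquad\text{and}\qquad\mathsf d(G)\le\mathsf D(G)\le(2n^2+3)\,\mathsf d(G).$$

*Proof.* We begin with the upper bound for $\mathsf d(G)$. Put
$$\kappa=\kappa(G),\qquad L=\lceil377\sqrt n\,\kappa\rceil,\qquad m=Ln(n+1)\le756\,n^{5/2}\kappa .$$
Let $G'$ be the stabilizer of the $G$-invariant tensors of degree at most $m$. It is self-adjoint, and we put $K'=G'\cap U$.

The groups $K$ and $K'$ have the same invariants in each word of length at most $m$, so their averaging operators agree there. With $\phi$ as in Lemma 5.3, this gives
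$$\int_{K'}\phi(uk^{-1})\,dk=\int_K\phi(uk^{-1})\,dk\qquad(u\in U).$$
Multiply by $\ell(u)$, integrate over $U$, and substitute $u=vk$. Writing $\delta=\pi^2\sqrt n/(2L)$, we obtain
$$\int_U\int_{K'}\ell(vk)\,\phi(v)\,dk\,dv=\int_U\ell(v)\,\phi(v)\,dv\le\delta .$$
Since $\ell(k)\le\ell(vk)+\mathrm{dist}(v,1)$, the mean of $\ell$ on $K'$ is at most $2\delta$.

For $u\in K'$, average the inequality $\ell(u)\le\ell(uk)+\ell(k)$ over $k\in K'$. This gives $\ell(u)\le4\delta$. As $377>120\pi$, we have $4\delta<\gamma/120$. By Lemma 5.2, $K'=K$, and taking Zariski closures gives $G'=G$.

For the lower bound, let $d=\mathsf d(G)$, and let $A$ be skew-Hermitian with $e^A\in K$ and $\|A\|<2\pi/d$. On a word of length at most $d$, the operator $A$ is diagonalizable, with imaginary eigenvalues of modulus less than $2\pi$. So $A$ kills every vector fixed by $e^A$. In particular it kills tensors that define $G$, and hence $A\in\mathfrak k$. Thus $\kappa(G)\le d$.

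The inequality $\mathsf d(G)\le\mathsf D(G)$ is immediate from the definitions. For the last inequality, apply Theorem 4.3 to a system that spans the invariants of degree at most $\mathsf d(G)$. ∎

Recall that an irreducible linear group is *primitive* if it permutes no decomposition of $V$ into two or more nonzero subspaces. By Clifford's theorem, its abelian normal subgroups consist of scalars.

**Proposition 5.5.**

*(a) If $G$ is finite, then $\kappa(G)$ is at most the largest order of an element of $G$.*

*(b) If $G$ is connected and semisimple, or is a primitive subgroup of $\mathsf{SL}(V)$, then $\kappa(G)\le\max(4\pi,n)$.*

*Proof.* (a) If $A\ne0$ and $e^A$ has order $o$, then $\|A\|\ge2\pi/o$.

(b) In both cases $\mathfrak k$ is semisimple or zero. Indeed, in the primitive case the connected center of $K^\circ$ consists of scalars of determinant $1$, so it is trivial.

Let $A$ be skew-Hermitian with $e^A\in K$ and $\|A\|<\min(\frac12,\frac{2\pi}n)$. Then $\mathrm{ad}\,A$ is given by the logarithmic series in $\mathrm{Ad}\,e^A$, so it preserves $\mathfrak k$. Every derivation of $\mathfrak k$ is inner. Hence $A=Z+C$, where $Z\in\mathfrak k$ and $C$ commutes with $\mathfrak k$.

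The operator $C$ is the average of the $K^\circ$-conjugates of $A$, so $\|C\|\le\|A\|$. Also $e^C=e^Ae^{-Z}\in K$. We show that $C=0$.

Suppose first that $G$ is connected and semisimple. Each eigenspace $E$ of $C$ is $K$-stable, and $K$ acts on it with determinant $1$. The eigenvalue $i\theta$ on $E$ therefore satisfies $\theta\dim E\in2\pi\mathbb Z$. Since $|\theta|<2\pi/n$, we get $\theta=0$.

Suppose next that $G$ is primitive. The element $e^C$ lies in the centralizer $\Gamma$ of $K^\circ$ in $K$, which is a finite normal subgroup of $K$. By a theorem of Frobenius [I, Ch. 14], two elements of a finite linear group commute if the eigenvalues of each lie in the interior of an arc of length $\pi/3$ on the unit circle. So the elements of $\Gamma$ whose eigenvalues have arguments in $(-\frac12,\frac12)$ generate an abelian normal subgroup of $K$. That subgroup consists of scalars. Hence $C=i\theta$ is scalar, and $\det e^C=1$ again gives $\theta=0$. ∎

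Since $756(2n^2+3)\le4000\,n^2$, Theorem 1.2 follows from Theorem 5.4 and Proposition 5.5.

### 5.3 Summary and limits of the results

For every reductive group defined by tensors of degree at most $d$, all relations among its tensor invariants follow from relations on $O(n^2d)$ strands. Some dependence on the group is unavoidable, as the cyclic subgroups of $\mathsf{GL}_1$ show. By Theorem 1.2, the number $\kappa(G)$ accounts for all of that dependence, up to a factor polynomial in $n$.

The results have two limitations.

- They bound the relations without exhibiting them. For $\mathsf S_n$, the explicit idempotent of [BH] gives more precise information, and it needs only $n$ strands.
- We have not determined the exact growth rate. Example 4.5 gives a lower bound of order $nd$, while Theorem 4.3 gives an upper bound of order $n^2d$. We do not know whether $O(nd)$ strands always suffice.
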